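\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Effective Local Monomialization in Zero and Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider a regular local ring $S$ dominating a regular local subring $R$. The extension is called monomial when, for suitable regular systems of parameters, the parameters of $R$ are units times monomials in those of $S$, and the exponent vectors are linearly independent. A monoidal transform along a valuation $\nu$ blows up a prime with regular quotient and localizes at the center of $\nu$.

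Cutkosky proved that an extension of local domains essentially of finite type over a field of characteristic zero can be made monomial by monoidal transforms of both rings along any given valuation. This is Theorem 1.1 of \cite{C2}. The case of a finite extension of quotient fields is in \cite{C1}. The theorem gives no estimate for the number of transforms or for the exponents, and \cite{C2} asks what happens in positive characteristic.

We show that for morphisms of smooth varieties of fixed dimension, these quantities are bounded by a polynomial in the degree, uniformly in the valuation. We also show that local monomialization holds in positive and in mixed characteristic, in all dimensions, once the residue characteristic exceeds the same polynomial.

\subsection{Degrees and stages}

Let $A$ be a field $k$, or a discrete valuation ring with quotient field $k$. Let $\Phi:X\to Y$ be a dominant morphism of integral quasi-projective $A$-schemes, with given projective embeddings, and let $K\subset K^*$ be the function fields. The \emph{degree of $\Phi$} is the degree of the closure of the graph of $\Phi_k$ in the Segre embedding. For $g\in K^*$, $\deg g$ is the least $e$ such that $g$ is a quotient of two forms of degree $e$ in the Segre coordinates.

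Consecutive monoidal transforms form a \emph{stage} if they are toric for one choice of regular parameters in the strict henselization of the first ring. This means that after base change, each center is an intersection of components of the total transform of the coordinate hyperplanes. Stages play the role of the Perron transforms of \cite{Z} and \cite{C2}.

\subsection{Effective local monomialization}

In the following theorems
$$c=(n+1)^{Cn^3},$$
where $C$ is a sufficiently large absolute constant.

\begin{Theorem}\label{Main}
Suppose that $X$ and $Y$ are smooth over $A$, that $X$ has relative dimension $n\ge1$, and that $\Phi$ has degree at most $d$, with $d\ge 2$. Suppose that the residue characteristic $p$ of $A$ is zero or greater than $d^c$. Let $\nu$ be a valuation of $K^*$ with a center on $X$, and let $R\subset S$ be the local rings of its centers on $Y$ and $X$.

Then there are sequences of monoidal transforms $R\to R'$ and $S\to S'$ along $\nu$, with centers of height two and with at most $c\log_2d$ stages, such that $S'$ dominates $R'$ and the extension is monomial. More precisely, there are regular systems of parameters $(x_i)$ of $R'$ and $(y_j)$ of $S'$, units $\delta_i\in S'$, and an $r\times s$ matrix $(c_{ij})$ of rank $r$, with
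\begin{equation}\label{form}
x_i=\delta_i\,y_1^{c_{i1}}\cdots y_s^{c_{is}}\quad(1\le i\le r),\qquad
x_{r+i}=y_{s+i}\quad(1\le i\le\dim R'-r).
\end{equation}
If $A=k$, then in addition:
\begin{enumerate}
\item each sequence has at most $d^c$ monoidal transforms;
\item $c_{ij}\le d^c$ for all $i,j$;
\item $x_1,\dots,x_r,y_1,\dots,y_s$, and two generators of each center, have degree at most $d^c$.
\end{enumerate}
\end{Theorem}

There is no condition on the rank or residue field of $\nu$, and $k$ need not be perfect. The bound on $p$ does not involve the coefficients of $\Phi$. Some condition on $p$ is necessary, by the counterexamples of \cite{C3}. An earlier positive result in characteristic $p$ is that of Cutkosky and Piltant \cite{CP}, for defectless extensions in dimension two.

In Section \ref{Lower} we show that the order $\log d$ for the number of stages is optimal, that the number of transforms can be of order $d^2$, and that exponents of order $d^n$ can be unavoidable. We do not know whether $c$ can be taken linear in $n$. Singular rings are allowed in \cite{C2}, and are first made regular by Hironaka's theorem. With that preliminary step Theorem \ref{Main} implies Theorem 1.1 of \cite{C2}, but our bounds do not cover the preliminary step.

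Refinements and other proofs of local monomialization in characteristic zero are given by Cutkosky \cite{C4} and by Belotto da Silva and Bierstone \cite{BB}. The closest quantitative results concern functions and ideals. Bierstone, Grigoriev, Milman and W\l odarczyk \cite{BGMW1} bound the complexity of resolution in dimension $n$ by a function in the Grzegorczyk class $\mathcal E^{n+3}$, and deduce resolution in very large characteristic; see also \cite{BGMW2}. Binyamini and Novikov \cite{BN} monomialize functions on polynomially many complex cells, using maps which are not birational.

We now describe the proof, which does not use Hironaka's theorem. It follows Jung's method \cite{J}. All discriminants are listed before blowing up, as in cylindrical decomposition and in \cite{BN}. The use of roots of derivatives as centers comes from cell decomposition \cite{Co}. As in \cite{C1}, \cite{C2} and \cite{BB}, we treat one component of $\Phi$ at a time, and split off the part which is algebraic over the earlier components. Logarithmic derivations are used for this purpose in \cite{BB}, and for relative resolution in \cite{ATW}. Two points make the process effective. The algebraic part can be found in a short list which does not depend on $\nu$ (Lemma \ref{Approx}). Also, the many Perron transforms needed for one variable have only polynomial total cost (Lemmas \ref{Ram} and \ref{Size}).

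\subsection{Morphisms of varieties}

In \cite{C2} a morphism is monomialized by quasi-complete varieties, which are patched from finitely many local solutions. We can bound the number of local solutions.

\begin{Theorem}\label{Cover}
Suppose that $A=k$ and that $\Phi$ is as in Theorem \ref{Main}. Then there are at most $d^c$ commutative diagrams
$$
\begin{array}{ccc}
X_\lambda&\longrightarrow&Y_\lambda\\
\downarrow&&\downarrow\\
X&\longrightarrow&Y
\end{array}
$$
with the following properties. Each vertical map is composed of open immersions and at most $d^c$ blow ups of smooth centers of codimension two. The top map is logarithmically smooth for simple normal crossings divisors. For every valuation with a center on $X$, localizing one of the diagrams at its centers gives a monomialization as in Theorem \ref{Main}.
\end{Theorem}

Our diagrams are local. For global toroidalization by general modifications see \cite{AK}, \cite{ADK} and \cite{ATW}, and for 3-folds by smooth blow ups see \cite{C5}.

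\section{Notations}\label{Not}

We keep the notation of Theorem \ref{Main}, and put $m=\operatorname{trdeg}_kK$. If $\nu$ is trivial on $k$ we replace $A$ with $k$. Thus $\nu$ dominates $A$. We extend $\nu$ to a fixed algebraic closure $\Omega$ of $K^*$. The letter $E$ stands for $K$ or $K^*$. A local domain $S$ has maximal ideal $m(S)$ and quotient field $Q(S)$.

For $N\ge d$, the symbol $N^\bullet$ denotes a bound $N^{(n+1)^{C'n}}$, where $C'$ is an absolute constant which may change from line to line. Applying $N\mapsto N^\bullet$ a fixed number of times gives a bound of the same form. Applying it $O(n^2)$ times to $d$ gives at most $d^c$. The height of a rational vector is the largest absolute value of its numerators and denominators.

Suppose that $t_1,\dots,t_j\in K^*$ are algebraically independent over $k$, and that $b\in\Omega$ is algebraic over $L_j=k(t_1,\dots,t_j)$. Let $P_b\in k[t_1,\dots,t_j][T]$ be an irreducible polynomial with root $b$, and let $\|b\|$ be its total degree. For $b\ne0$, let $\Delta_b\in k[t_1,\dots,t_j]$ be the product of the leading coefficient, the constant coefficient and the discriminant of $P_b$.

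\emph{When $p>0$, the polynomials in $T$ which occur below, including the $P_b$, are assumed to have total degree less than $p$.} This is verified in Section \ref{Mono}. In particular $\Delta_b\ne0$. Conditions involving $p$ are void when $p=0$.

We will use three standard estimates. The last two are forms of B\'ezout's inequality \cite[8.4, 12.3]{F}.
\begin{enumerate}
\item[(D1)] The function $\deg$ is subadditive on sums, products and quotients. A polynomial of degree $e$ in $g_1,\dots,g_l$ has degree at most $e\sum\deg g_i$.
\item[(D2)] For $g_i\in K^*$, the variety $\Spec k[g_1,\dots,g_l]\subset\mathbf A^l$ has degree at most $d(1+\sum\deg g_i)^n$.
\item[(D3)] Suppose that $\|b_1\|,\dots,\|b_l\|\le N$, that $P$ has total degree at most $N$, and that $P(t,b_1,\dots,b_l,T)\ne0$. Then its roots $b$ satisfy $\|b\|\le N^{l+1}$.
\end{enumerate}

We also use two results of Kato on fine logarithmic schemes \cite[3.12, 3.5]{K}.
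\begin{enumerate}
\item[(K1)] A morphism of log smooth schemes over a common base is log smooth if the pullback on logarithmic differentials is locally split injective.
\item[(K2)] A log smooth scheme over $\Spec R$, where $R$ has a chart $P$, is \'etale locally strict and smooth over $\Spec R\otimes_{\mathbf Z[P]}\mathbf Z[P']$. Here the kernel of $P^{gp}\to P'^{gp}$ and the torsion of its cokernel are finite of invertible order.
\end{enumerate}

\section{Charts along a valuation}

\begin{Definition}
A \emph{chart} of $E$ is a regular local ring $S$, essentially of finite type over $A$, with quotient field $E$ and dominated by $\nu$, together with a part $x_1,\dots,x_r$ of a regular system of parameters. We require that $\Spec S$, with the divisor $x_1\cdots x_r=0$, be log smooth over $\Spec A$ with the log structure $A\setminus\{0\}$. We call the $x_i$ the \emph{equations} of the chart. They may be multiplied by units.
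\end{Definition}

In particular $r\le n+1$ and $k\subset S[1/x]$, where $1/x=1/(x_1\cdots x_r)$. The module $W(S)\subset\Omega_{E/k}$ of logarithmic differentials is free, and is generated by $\dd S$ and the $\dlog x_i$. The rings $R$ and $S$ of Theorem \ref{Main} are the \emph{initial charts}. They have no equations if $A=k$. Otherwise their one equation is a uniformizer of $A$.

We change charts by two kinds of \emph{moves}.

\emph{Blowing up $(x_i,x_j)$.} If $\nu(x_i)\le\nu(x_j)$, let $S'$ be the localization of $S[x_j/x_i]$ at the center of $\nu$. We replace $x_j$ with $x_j/x_i$, and drop this equation if it is a unit. This is a monoidal transform. It is log \'etale, so $W(S')=S'W(S)$.

\emph{Adjoining $z$.} Suppose that $z\in m(S)$ and that $\dd z$ is part of a basis of $W(S)$. Since $\dd$ maps $(x_1,\dots,x_r)+m(S)^2$ into $m(S)W(S)$, the elements $x_1,\dots,x_r,z$ are part of a regular system of parameters. By (K1), $\Spec S\to\Spec A[z]$ is log smooth. It remains so when $z=0$ is added to both log structures. We obtain a chart with the same ring, and with module $W(S)+S\dlog z$.

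Let $S^{sh}\subset\Omega$ be the strict henselization dominated by $\nu$. For $q$ prime to $p$, the ring $S_q=S^{sh}[x_1^{1/q},\dots,x_r^{1/q}]$ is regular and local. Put
$$\tilde S=\bigcup_qS_q,\qquad \tilde W=\tilde W(S)=\tilde S\otimes_SW(S).$$
The ring $\tilde S$ is faithfully flat over $S$ and is dominated by $\nu$. A \emph{monomial} of $S$ is an element $ux^\gamma\in Q(\tilde S)$, where $u$ is a unit of $\tilde S$. Its \emph{exponent} $\gamma\in\mathbf Q^r$ may have negative entries. Divisibility and association refer to $\tilde S$. Two monomials are \emph{comparable} if one divides the other.

We have $\dd\tilde S\subset\tilde W$, and $\dlog M\in\tilde W$ for every monomial $M$. If $S\subset S'$ are charts and the $x_i$ are monomials of $S'$, then $\tilde S\subset\tilde S'$. Hence monomials remain monomials under moves. We write $\mu_i$ for the order along $x_i$ on $Q(\tilde S)$.

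\begin{Lemma}\label{Chain}
If $M_1$, $M_2$ and $M_1-M_2$ are monomials, then $M_1$ and $M_2$ are comparable.
\end{Lemma}

\begin{proof}
Divide by the greatest common divisor in some $S_q$. If neither quotient is a unit, their difference is a nonunit which no $x_i^{1/q}$ divides. It is then not a monomial.
\end{proof}

The next lemma is the Abhyankar--Jung theorem.

\begin{Lemma}\label{AJ}
Suppose that $t_1,\dots,t_j\in E$ and that $b\ne0$ is algebraic over $L_j$. If $t_1,\dots,t_j$ and $\Delta_b$ are monomials of $S$, then so is $b$.
\end{Lemma}

\begin{proof}
The polynomial $P_b$ defines a finite \'etale algebra over $S^{sh}[1/x]$, whose Galois closure has degree prime to $p$. Abhyankar's lemma \cite[XIII, 5.3]{SGA} says that such an algebra splits over some $S_q[1/x]$. The extreme coefficients of $P_b$ are units of this ring, so $b$ is a unit of it. Finally, $S_q$ is factorial.
\end{proof}

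The \emph{record} of a sequence of moves from an initial chart is the list of its moves and of the equations of all its charts. The sequence has \emph{size} at most $N$ if it has at most $N$ moves and all these equations have degree at most $N$. When we count records, choices which are not dictated by $\nu$ are made by fixed rules.

\begin{Lemma}\label{Order}
Suppose that $A=k$ and that $S$ is reached by a sequence of size at most $N$.
\begin{enumerate}
\item For a given record and given affine coordinates on the initial chart, there are at most $N^\bullet$ possibilities for $\mu_i|E$.
\item If $0\ne g\in E$ and $\deg g\le N$, then $|\mu_i(g)|\le N^\bullet$.
\item If $t_1,\dots,t_j\in E$ have degree at most $N$, then the exponent of a monomial $b$ with $\|b\|\le N$ has height at most $N^\bullet$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $V$ be the affine variety generated by the affine coordinates, the equations in the record, and the quotients introduced by the blow ups. It has degree at most $N^\bullet$ by (D2), and $S$ is a local ring of $V$. The valuation $\mu_i$ is given by a component of the hyperplane section $x_i=0$, which proves (1). For (2), assume that $\mu_i(g)>0$ and add $g$ to the generators. Then $\mu_i(g)$ is the multiplicity of a component of a hyperplane section. For (3), two terms of the equation $P_b(b)=0$ have the same order, and (2) applies to their coefficients.
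\end{proof}

\section{Perron transforms}

A sequence of blow ups, with no adjoining, is described by a unimodular matrix $U$ with nonnegative entries, such that $x^\gamma=(x')^{\gamma U}$. Here dropped equations are kept formally. Let $|U|$ be the norm of $\gamma\mapsto\gamma U$ for the maximum norm.

\begin{Lemma}\label{Perron}
Suppose that $a\in\mathbf Z^r$ has entries of absolute value at most $e$, where $e\ge2$. There is a sequence of blow ups with $|U|\le e^{8r}$ after which $x^a$ or $x^{-a}$ is regular. For given $a$ and varying $\nu$, at most $e^{O(r^3)}$ sequences occur.
\end{Lemma}

\begin{proof}
We follow the exponent of $x^a$, ignoring dropped entries. Blowing up $(x_i,x_j)$ replaces one of $a_i,a_j$ with $a_i+a_j$, and keeps or drops the other. We stop when entries of both signs are no longer present.

Let $H=\max|a_i|$. As long as there are entries $a_i>2H/3$ and $a_j<-2H/3$, blow up $(x_i,x_j)$. Since $|a_i+a_j|<H/3$, this happens at most $r$ times, and the norm is at most $2^r$. Changing the sign of $a$ if necessary, we may then assume that all positive entries are at most $2H/3$.

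Let $a_i=h$ be the largest positive entry. In one round, we blow up $(x_i,x_j)$ for an index with $a_j\le-h$, as long as there is such an index and the $i$-th entry is still $h$. The norm of a round is at most $2(1+H/h)\le4H/h$. At its end, either all entries lie in $[-h,h]$, or there is one positive entry fewer. In the second case we begin another round.

There are at most $r$ rounds, and $h$ does not increase. Let $h$ be its last value. We have now either stopped, or reduced $H$ to at most $h$. Since $H/h\ge3/2$, the norm so far is at most
$$(8H/h)^r\le(H/h)^{7r}.$$
Repeat the procedure. The ratios telescope, and a last pass with no rounds contributes at most $2^r$. Thus $|U|\le2^re^{7r}\le e^{8r}$.

The outcome of each comparison can be read from the exponent of the quotient in the final chart. So $U$ and the set of dropped indices determine the sequence. This gives the count.
\end{proof}

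Each blow up increases the sum of the entries of $U$. Hence there are at most $r|U|$ blow ups.

\begin{Lemma}\label{Regular}
Suppose that at most $2n+2$ monomials of nonnegative value are given. After a sequence of blow ups they all lie in $\tilde S$.

Suppose further that $A=k$, that $S$ is reached by a sequence of size at most $N$, and that the exponents have height at most $N$. Then $|U|$, the size of the extended sequence, and the number of possible extensions of the record are at most $N^\bullet$.
\end{Lemma}

\begin{proof}
Clear denominators, and apply Lemma \ref{Perron} to each monomial in turn. If the inverse of one of them becomes regular, then it has value zero and is a unit. Each application raises the bound to a power $O(n)$. The new equations are Laurent monomials in the old ones, with exponents bounded by Cramer's rule. There are at most $N^\bullet$ choices for the given exponents, so the count also follows from Lemma \ref{Perron}.
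\end{proof}

In particular, a monomial $M$ can be made comparable with all members of a finite set of monomials which is totally ordered by divisibility. It suffices to compare $M$ with its two neighbors in value.

\section{Transforms in one variable}

A finite set $\mathcal F$ of nonzero polynomials in $T$ is \emph{closed} if it contains the derivative of each nonconstant member.

\begin{Theorem}\label{One}
Suppose that $S$ is a chart of $E$, that $k\subset L\subset E$ is a subfield, and that $f\in E$ is transcendental over $L$. Let $\mathcal F\subset L[T]$ be closed, with set of roots $Z\subset\Omega$. Suppose that:
\begin{enumerate}
\item[(a)] $Z\subset Q(\tilde S)$, and differences of distinct roots are monomials.
\item[(b)] There are $b_0\in Z$ and a monomial $M$ dividing $f-b_0$, and $\tilde W$ has a basis
$$(\omega,\ \dd(f-b_0)/M,\ \theta).$$
Here $\omega$ and $\theta$ are tuples, and $\omega$ spans the same $Q(\tilde S)$-space as $\dd L$.
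\end{enumerate}
Choose $b\in Z$ with $\nu(f-b)$ maximal. Then there is a sequence of moves after which $f-b'$ is a monomial for every $b'\in Z$, and $(\omega,\dlog(f-b),\theta)$ is a basis of $\tilde W$. All new equations are Laurent monomials in the old ones and in the elements $h_G=G(f)/G'(f)$, for nonconstant $G\in\mathcal F$.
\end{Theorem}

\begin{proof}
By Lemma \ref{Chain}, the nonzero elements $b-b'$, $b'\in Z$, are totally ordered by divisibility. We call them the chain. Suppose that $M$ divides a nonzero difference $v$ of roots. Then $\dd v/M=(v/M)\dlog v$ lies in $\tilde W$ and in the span of $\omega$, so it is an $\tilde S$-combination of $\omega$. Thus in (b) we may replace $b_0$ with any root $b'$ such that $M$ divides $b'-b_0$.

Call a monomial $M$ \emph{admissible} if it is comparable with the chain and (b) holds with $b_0=b$. We open by making the given $M$ comparable with the chain. Since $\nu(b-b_0)\ge\nu(M)$, it is then admissible.

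Suppose that $M$ is admissible and $\nu(f-b)=\nu(M)$. Then $f-b$ is an associate of $M$. By the choice of $b$,
$$\nu(f-b')=\min\{\nu(f-b),\nu(b-b')\}.$$
So $f-b'$ is an associate of whichever of $f-b$ and $b-b'$ divides the other, and we are done.

Suppose now that $M$ is admissible and $\nu(f-b)>\nu(M)$. We perform the following \emph{step}. Put
$$Z_M=\{b'\in Z\mid (f-b')/M\in m(\tilde S)\}.$$
If $\nu(b-b')>\nu(M)$, then $b'\in Z_M$. Otherwise $f-b'$ is an associate of $b-b'$, which divides $M$. Thus $Z_M$ is the set of roots with $\nu(f-b')>\nu(M)$, and it contains $b$.

Let $G\in\mathcal F$ have least degree among the members with a root in $Z_M$. Say it has $l$ roots there, counted with multiplicity. Scale $G(f+MT)$ so that the least value of its coefficients is zero. Its reduction vanishes to order $l$ at $T=0$. Since $p\nmid l$, the derivative of the reduction vanishes to order $l-1$. So $G'$ has $l-1$ roots in $Z_M$, and $l=1$. Let $a$ be the root of $G$ in $Z_M$. In
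$$\frac{f-a}{h_G}=1+\sum_{a'}\frac{f-a}{f-a'},$$
where $a'$ runs over the other roots of $G$ with multiplicity, each summand lies in $m(\tilde S)$. Hence $h_G$ is an associate of $f-a$.

Put $u=(f-a)/M\in m(\tilde S)$. Then $\dd u\equiv\dd(f-a)/M$ modulo $m(\tilde S)\tilde W$, so $\dd u$ is part of a basis. In particular no $x_i^{1/q}$ divides $u$. Therefore $\mu_i(M)=\mu_i(h_G)\in\mathbf Z$ for all $i$, and we may assume that $M=x^\gamma\in E$. Now
$$z=h_G/M\in E\cap\tilde S=S$$
is an associate of $u$, and $\dd z$ is part of a basis of $W(S)$. We adjoin $z$. Then $f-a$ is a monomial. Since $\dd(f-a)/M=u\dlog(f-a)$, the new module $\tilde W$ has the basis $(\omega,\dlog(f-a),\theta)$.

If $\nu(f-a)=\nu(f-b)$, this is the last step. We close by making $f-a$ comparable with the chain. It is then admissible, and we finish as above.

Otherwise $\nu(f-a)=\nu(b-a)$. Let $\alpha\ge0$ be the exponent of $(b-a)/M$, so that $\nu(z)=\nu(x^\alpha)$. The least common denominator $e$ of the entries of $\alpha$ is the \emph{index} of the step. Write $\alpha=\lfloor\alpha\rfloor+\beta$. By blow ups of the form $(z,x_j)$, replace $z$ with $z_1=z/x^{\lfloor\alpha\rfloor}$. If $e=1$, then $z_1$ is a unit and is dropped. If $e>1$, apply Lemma \ref{Perron} to $z_1^e/x^{e\beta}$, whose exponent has entries of absolute value at most $e$. It becomes a unit.

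In both cases $f-a$ is now an associate of $b-a$. Thus $b-a$ is admissible, and we take it as the new $M$. The new set $Z_M$ is contained in the old one and omits $a$. So there are at most $|Z|$ steps.
\end{proof}

\begin{Lemma}\label{Ram}
Suppose that the members of $\mathcal F$ have degree at most $N$. Then the product of the indices is at most $N$, and the sequence of Theorem \ref{One} has at most $\log_2N+2$ stages.
\end{Lemma}

\begin{proof}
At the start of a step, let $F=Q(S^{sh})$ and $I=\operatorname{Gal}(Q(\tilde S)/F)$. The group $I$ preserves $Z_M$, so it fixes $a$. It acts trivially on the residue field of $\tilde S$, and multiplies $x^\alpha$ by roots of unity of order prime to $p$. An element of $I$ which fixes $b$ fixes $(b-a)/M$, and hence fixes $x^\alpha$. So $x^\alpha\in F(b)$.

Now $x^\alpha$ has degree $e$ over $F$. It lies in the field $F'$ of the next step, because $(x^\alpha/z)^e$ is a unit there. Hence $[F'(b):F']\le[F(b):F]/e$. This proves the first statement.

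Divide the steps into consecutive groups, each ending at the first step which has index greater than one or is the last step. There are at most $\log_2N+1$ groups. We show that each group is one stage. Number its steps $1,\dots,l$, with data $M_i,a_i,z_i,\alpha_i$. The equations $x$ are the same at the start of each of these steps, so the group $I$ of step $l$ maps onto that of step $1$. Thus, at the start of step $1$,
$$\zeta=(f-a_l)/M_1\in S^{sh}.$$
As with $u$, its differential is part of a basis, so $(x,\zeta)$ is part of a regular system of parameters. For $i<l$, $(a_i-a_l)/M_i$ is an associate of $x^{\alpha_i}$. Each center in step $i$ has the form $(z_i/x^\gamma,x_j)$, where $x^\gamma x_j$ divides $x^{\alpha_i}$. After base change it therefore equals $((f-a_l)/(M_ix^\gamma),x_j)$. Also $z_l$ is an associate of $\zeta/x^{\alpha_1+\dots+\alpha_{l-1}}$. So the whole group is toric in $(x,\zeta)$. The opening blow ups form one more stage.
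\end{proof}

\begin{Lemma}\label{Size}
Suppose that $A=k$. Suppose that $N$ bounds the size of the sequence leading to $S$, the number and degrees of the members of $\mathcal F$, the degrees of the $h_G$, and the heights of the exponents of $M$ and of the differences of roots. Then the extended sequence can be taken of size at most $N^\bullet$. If $f$, $\mathcal F$ and the record up to $S$ are fixed, at most $N^\bullet$ extensions of the record occur.
\end{Lemma}

\begin{proof}
There are at most $N^2$ steps. Follow the exponent of a monomial of the starting chart. The opening and closing blow ups multiply its norm by at most $N^\bullet$. Adjoining $z$, and dividing $z$ by $x_j$, do not change it. A step of index $e$ multiplies it by at most $e^{8(n+1)}$. By Lemma \ref{Ram} the total factor is at most $N^\bullet$. Hence every $\alpha$, and the number of moves, are at most $N^\bullet$. Each $h_G=zM$ which is used has exponent at most $N^\bullet$ during its own step. Afterwards it is an associate of $b-a$.

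In each chart, every equation is a Laurent monomial in the starting equations and the $h_G$ used so far. We may replace it with any other such Laurent monomial having the same exponent. This condition is a solvable integral linear system with at most $n+1$ rows, whose coefficients and number of unknowns are at most $N^\bullet$. Choose a maximal nonzero minor, reduce the other unknowns modulo this minor, and solve for the rest by Cramer's rule. This gives an integral solution bounded by $N^\bullet$. So all equations can be chosen of degree at most $N^\bullet$.

The extension of the record is determined by the following data:
\begin{enumerate}
\item[(i)] the starting exponent of $M$, and the number of steps;
\item[(ii)] for each $G\in\mathcal F$, the multiset of the starting exponents of the $b-b'$ with $G(b')=0$, with $\infty$ written when $b'=b$;
\item[(iii)] the outcomes of the applications of Lemmas \ref{Perron} and \ref{Regular}.
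\end{enumerate}
Indeed, at each step these determine $G$ and $\alpha$. There are at most $N^\bullet$ possibilities for (i).

The vectors in (ii) are totally ordered componentwise. So each multiset is recovered, by sorting, from the multisets of its coordinates. Fix $\mu_i|E$, for which Lemma \ref{Order} leaves at most $N^\bullet$ choices. Its extensions to $\Omega$ are conjugate over $E$, and conjugation permutes the roots of each $G$. So the family of multisets of $i$-th coordinates takes at most $|Z|$ values. Thus there are at most $N^\bullet$ possibilities for (ii).

In (iii), the opening and closing have at most $N^\bullet$ outcomes, and a step of index $e$ has at most $e^{O(n^3)}$. By Lemma \ref{Ram}, the product of the branching numbers along any path in the tree of outcomes is at most $N^\bullet$. By induction on depth, such a tree has at most $N^\bullet$ leaves.
\end{proof}

\section{Adapted charts}

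Let $t_1,\dots,t_l\in E$ be algebraically independent over $k$. Consider closed sets $\mathcal F_j\subset k[t_1,\dots,t_{j-1}][T]$ containing $T$, for $1\le j\le l$. Let $Z_j$ be the set of roots of $\mathcal F_j$. An element $b$, algebraic over $L_j$, is \emph{controlled at level $j$} if $b=0$, or $j=0$, or $\Delta_b=G(t_j)$ for some $G\in\mathcal F_j$.

\begin{Definition}
The sequence $(\mathcal F_1,\dots,\mathcal F_l)$ is a \emph{system} for $t_1,\dots,t_l$ if, for each $j$, the leading coefficients of the members of $\mathcal F_j$ and the differences of elements of $Z_j$ are controlled at level $j-1$. Fix $b_j\in Z_j$ with $\nu(t_j-b_j)$ maximal, and put $w_j=t_j-b_j$. A chart is \emph{adapted} to the system if all $t_j-b$, for $b\in Z_j$, are monomials, and $\dlog w_1,\dots,\dlog w_l$ are part of a basis of $\tilde W$.
\end{Definition}

Suppose that $t_i-b$ is a monomial for all $i\le j$ and $b\in Z_i$. By induction and Lemma \ref{AJ}, the $G(t_i)$, for $G\in\mathcal F_i$ and $i\le j$, are monomials. So are all nonzero elements controlled at a level $\le j$.

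\begin{Lemma}\label{Adapt}
Suppose that a system is given, and that for some $b_j^0\in Z_j$ the $t_j-b_j^0$ are monomials whose logarithmic differentials are part of a basis of $\tilde W$. Then $l$ applications of Theorem \ref{One} give an adapted chart.
\end{Lemma}

\begin{proof}
For $j=1,\dots,l$ apply the theorem to $\mathcal F_j$, with $f=t_j$, $L=L_{j-1}$, $M=t_j-b_j^0$ and $\omega=(\dlog w_1,\dots,\dlog w_{j-1})$. Include the later $\dlog(t_i-b_i^0)$ in $\theta$. Condition (a) holds by the preceding remark, since $0\in Z_j$.
\end{proof}

Suppose that a chart of $K^*$ is adapted to a system for $t_1,\dots,t_n$. Let $\partial_1,\dots,\partial_n$ be the derivations dual to the basis $\dlog w_1,\dots,\dlog w_n$. They preserve $M\tilde S$ for every monomial $M$. Hence $\mu_i(\partial_jv)\ge\mu_i(v)$ for all $v\in Q(\tilde S)$. On elements algebraic over $L_j$ we have $\partial_j=w_j\,\partial/\partial t_j$.

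For $g$ algebraic over $L_j$ and $a\in Z_j$, write
\begin{equation}\label{Taylor}
P_g(t_1,\dots,t_{j-1},a+w,T)=\sum_iP_{g,a,i}(T)\,w^i.
\end{equation}
The roots of the nonzero $P_{g,a,i}$ are algebraic over $L_{j-1}$, and there is at least one such root. If $\partial g/\partial t_j=0$, then $P_g$ does not involve $t_j$, and $g$ is itself such a root.

\begin{Lemma}\label{Approx}
Suppose that $g$ and $M=\partial_jg$ are monomials. Let $B$ be the set of roots of the nonzero $P_{g,b_j,i}$. Suppose that the elements of $B$ and their differences are zero or monomials. Then $M$ divides $g-g'$ for some $g'\in B$.
\end{Lemma}

\begin{proof}
Let $\mu$ be one of $\mu_1,\dots,\mu_r$. We first show that $\mu(g-g')\ge\mu(M)$ for some $g'\in B$. Suppose not. Since $\partial_jg\ne0$, $g$ is transcendental over $L_{j-1}$. So when $P_{g,b_j,i}\ne0$, the element $v_i=P_{g,b_j,i}(g)w_j^i$ is nonzero, and
$$\frac{\partial_jv_i}{v_i}=i+\sum_{g'}\frac{M}{g-g'}.$$
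The sum is over the roots of $P_{g,b_j,i}$ with multiplicity, and it has positive order.

Let $v_{i_0}$ have least order, and let $\tau_i$ be the class of $v_i/v_{i_0}$ in the residue field of $\mu$. The derivation $\partial_j$ acts on this field, and $\partial_j\tau_i=(i-i_0)\tau_i$. These eigenvalues are distinct, by our assumption on degrees. So the nonzero $\tau_i$ are linearly independent over the prime field. But $\tau_{i_0}=1$, and $\sum\tau_i=0$ by (\ref{Taylor}). This is a contradiction.

Now consider the elements $(g-g')/M$, for $g'\in B$. They lie in some $S_q[1/x]$, and their nonzero differences are monomials. Choose one of them, $v$, for which the set $J=\{i\mid\mu_i(v)\ge0\}$ is maximal. Suppose that $i\notin J$. By the first part, another of them, $v'$, has $\mu_i(v')\ge0$. By maximality, $\mu_h(v')<0$ for some $h\in J$. Put $\alpha=-\mu_i(v)$ and $\beta=-\mu_h(v')$. The monomial $x_i^\alpha x_h^\beta(v-v')$ is a unit in the localization of $S_q$ at $(x_i^{1/q},x_h^{1/q})$. However, both $x_h^\beta(x_i^\alpha v)$ and $x_i^\alpha(x_h^\beta v')$ lie in the maximal ideal of this localization. So $J$ contains every index, and $v\in S_q$.
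\end{proof}

\begin{Theorem}\label{Add}
Suppose that a chart $S$ of $K^*$ is adapted to a system $(\mathcal F_j)$ for $t_1,\dots,t_l$, where $l\ge0$. Suppose that $t_{l+1},\dots,t_n\in K^*$ are monomials such that
$$\dlog w_1,\dots,\dlog w_l,\ \dlog t_{l+1},\dots,\dlog t_n$$
is a basis of $\tilde W$. Let $f\in K^*$ be transcendental over $L_l$. Then $n+1$ applications of Theorem \ref{One} and one of Lemma \ref{Regular} give a chart adapted to a system for $t_1,\dots,t_l,f$.

The polynomials used depend only on $t_1,\dots,t_n$, $f$ and $(\mathcal F_j)$. If $N$ bounds $\deg f$, the $\deg t_j$, and the number and total degrees of the given polynomials, then $N^\bullet$ bounds the number and total degrees of the polynomials used.
\end{Theorem}

\begin{proof}
The $\dd t_j$ are a basis of $\Omega_{K^*/k}$, so $t_1,\dots,t_n$ is a transcendence basis. By descending induction we construct closed sets $\mathcal F_j'$, and for $j\ge l$ finite sets $B_j$ of elements algebraic over $L_j$.

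Put $B_n=\{f\}$. For $j>l$, once $\mathcal F_j'$ is known, let $B_{j-1}$ consist of the roots of all nonzero $P_{g,a,i}$, where $g\in B_j$ and $a$ is a root of $\mathcal F_j'$. Let $\mathcal G$ be the closed set generated by $T$ and the $P_g$, $g\in B_l$. Let $\mathcal F_j'$ be the closed set generated by $T$, by $\mathcal F_j$ if $j\le l$, and by the polynomials needed to control the following elements at level $j$:
\begin{enumerate}
\item[(i)] if $j<n$, the leading coefficients and differences of roots of $\mathcal F'_{j+1}$;
\item[(ii)] if $j>l$, the elements $g\in B_j$, their differences, and the $\partial g/\partial t_j$;
\item[(iii)] if $j=l$, the leading coefficients and differences of roots of $\mathcal G$.
\end{enumerate}
Then $(\mathcal F_1',\dots,\mathcal F_n')$ is a system for $t_1,\dots,t_n$, and $(\mathcal F_1',\dots,\mathcal F_l',\mathcal G)$ is a system for $t_1,\dots,t_l,f$. By (D2), $\|f\|\le N^\bullet$. By (D3), each level raises the bound on degrees and cardinalities to an absolute power. This proves the last statement.

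Adapt the chart to $(\mathcal F_1',\dots,\mathcal F_n')$ by Lemma \ref{Adapt}. For this, take $b_j^0$ to be the old $b_j$ if $j\le l$, and $0$ if $j>l$. From now on $w_j$ refers to the new system. The nonzero elements and differences of every $B_j$ are now monomials, and so are the nonzero derivatives in (ii).

Put $g_n=f$. Given $g_j\in B_j$ with $j>l$, put $M_j=\partial_jg_j$. If $M_j=0$, put $g_{j-1}=g_j$. Otherwise $M_j$ is a monomial, and Lemma \ref{Approx} gives $g_{j-1}\in B_{j-1}$. In both cases
$$g_j-g_{j-1}\in M_j\tilde S.$$
Some $M_j$ is nonzero, because $f$ is transcendental over $L_l$. Let $j$ be the largest index for which $\nu(M_j)$ is minimal, and put $M=M_j$. By Lemma \ref{Regular} we may arrange that $M$ divides every $M_i$. The basis of $\tilde W$ is unchanged. Then $M$ divides $f-g_l$, and $M_i/M\in m(\tilde S)$ for $i>j$. Therefore
$$\partial_j(f-g_l)=M+\sum_{i>j}\partial_j(g_i-g_{i-1})$$
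is an associate of $M$. So $\dd(f-g_l)/M\in\tilde W$ can replace $\dlog w_j$ in the basis. We finish by applying Theorem \ref{One} to $\mathcal G$, with $L=L_l$, $b_0=g_l$ and $\omega=(\dlog w_1,\dots,\dlog w_l)$.
\end{proof}

\section{Monomialization}\label{Mono}

\begin{Lemma}\label{Dom}
Suppose that $R\to R'$ is a sequence of moves, and that $S'$ is a chart of $K^*$ containing $R$. Suppose that all equations in the sequence are monomials of $S'$. Then after one application of Lemma \ref{Regular}, $S'$ dominates $R'$. If $A=k$ and the sequences leading to $R'$ and $S'$ have size at most $N$, the exponents in this application have height at most $N^\bullet$.
\end{Lemma}

\begin{proof}
The ring $R'$ is the localization at the center of $\nu$ of a ring $R[g_1,\dots,g_h]$, where the $g_i$ are quotients of equations. Write $g_i=u_ix^{\gamma_i}$, where $x$ denotes the equations of $R'$, $\gamma_i\ge0$, and $u_i$ is a unit of $R'$. The $u_i$ are monomials of $S'$ of value zero. Choose at most $n+1$ of them whose exponents span the same $\mathbf Q$-space as all of them. Apply Lemma \ref{Regular} to these and to the $x_j$. The chosen $u_i$ become units, and hence so do all the $u_i$. Thus all $g_i$ lie in $S'$. The bound follows from (D1) and Lemma \ref{Order}.
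\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Choose standard affine pieces of $X$ and $Y$ containing the centers. Among the affine coordinates, increased by $1$ where necessary, there are units $t_1,\dots,t_m\in R$ whose logarithmic differentials are a basis of $W(R)$. Choose units $u_1,\dots,u_n\in S$ in the same way. All of these have degree at most $1$.

\emph{The source.} For $l=0,\dots,m-1$, apply Theorem \ref{Add} with $f$ equal to the next coordinate $t_{l+1}$ of $Y$. The $n-l$ auxiliary monomials in that theorem are chosen anew each time, as follows. Let $\Sigma$ consist of the $u_i$ and the $h_G$ used so far. Its elements are monomials. Their logarithmic differentials generate $W$, since a blow up only extends scalars, and adjoining $h_G/M$ adds $\dlog h_G$. So the basis can be completed from $\Sigma$.

Suppose that $N$ bounds the number and degrees of the elements of $\Sigma$ and of the current system. By Theorem \ref{Add} and (D1), $N^\bullet$ bounds them after the next application. This does not involve the exponents of the blow ups, so it holds for both kinds of $A$. All polynomials therefore have total degree at most $d^c$. By induction, the assumption of Section \ref{Not} is satisfied.

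We obtain a chart $S'$ adapted to a system for $t_1,\dots,t_m$.

\emph{The target.} By Lemma \ref{Adapt}, with all $b_j^0=0$, there is a sequence $R\to R'$ such that $R'$ is adapted to the same system. We use the same $w_j$ on both sides. The equations in this sequence are Laurent monomials in elements of $k$ and in the $G(t_j)/G'(t_j)$, so they are monomials of $S'$. By Lemma \ref{Dom} we may assume that $S'$ dominates $R'$.

Let $x_1,\dots,x_r$ and $y_1,\dots,y_s$ be the equations of $R'$ and $S'$, and write $x_i=\delta_i\prod y_j^{c_{ij}}$. Suppose that $(c_{ij})$ has rank less than $r$. Then its minors give a nonzero integral vector $a$ such that $x^a$ is a unit of $S'$. By Lemma \ref{Regular} we can make $x^a$ a unit of $R'$. This drops an equation, since $aU\ne0$. We then apply Lemma \ref{Dom} again. After at most $m+1$ repetitions, $(c_{ij})$ has rank $r$.

\emph{The form (\ref{form}).} The $\dlog w_j$ are a basis of $\tilde W(R')$ and part of a basis of $\tilde W(S')$. By (K1), $R'\to S'$ is log smooth. Apply (K2) with $P=\mathbf N^r$, and let $F$ be the face of $P'$ which maps to units. The set $P'\setminus F$ contains the image of $P\setminus\{0\}$, and it generates the ideal $(y)$. So $S'/(y)$ is \'etale locally smooth over $(R'/(x))[F^{gp}]$. The torsion of $F^{gp}$ has invertible order. Hence $R'/(x)\to S'/(y)$ is essentially smooth, and it sends a regular system of parameters to part of one. Lifting these parameters to $R'$ gives (\ref{form}).

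\emph{The bounds.} We have applied Theorem \ref{One} and Lemma \ref{Regular} $O(n^2)$ times. Lemma \ref{Ram} and the bound on degrees give at most $c\log_2d$ stages, after enlarging $C$.

Suppose that $A=k$. Before one of these applications, let $N$ bound the sizes of both sequences, and the number and degrees of the polynomials and functions in use. The monomials passed to the application are differences of roots, elements $t_j-b$, the $M_j$ of Theorem \ref{Add} or their quotients, the monomials of Lemma \ref{Dom}, or $x^a$. Their exponents have height at most $N^\bullet$, by (D3) and Lemmas \ref{Order} and \ref{Dom}. By Lemmas \ref{Regular} and \ref{Size}, the sizes are at most $N^\bullet$ afterwards. So the final sizes are at most $d^c$, which gives (1) and (3). One more use of Lemma \ref{Order} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cover}]
The graph of $\Phi$ is geometrically reduced. A geometric component of degree $e$ carries at most $e+n$ independent linear forms. After discarding linearly dependent coordinates, $X$ and $Y$ therefore have at most $d(n+1)$ homogeneous coordinates. So there are at most $d^\bullet$ choices of affine pieces and of the $t_j$ and $u_i$.

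With $N$ as above, each selection from $\Sigma$ has at most $N^\bullet$ outcomes. These selections determine the systems. Each of the $O(n^2)$ applications extends the record in at most $N^\bullet$ ways, by Lemmas \ref{Regular} and \ref{Size}. Thus at most $d^c$ pairs of records occur as $\nu$ varies.

Fix such a pair, and perform its moves on the affine pieces. After each move, restrict to the largest open set on which the listed equations are regular and define smooth divisors with smooth transversal intersections. This gives $Y_\lambda$ and a variety over $X$. Let $X_\lambda$ be the largest open subset of the latter on which the rational map to $Y_\lambda$ is a log smooth morphism for these divisors. Every valuation with this pair of records has its centers in all these open sets. Its sequences $R\to R'$ and $S\to S'$ are the localizations at these centers.
\end{proof}

\section{Lower bounds}\label{Lower}

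In these examples $k=\mathbf C$ and $\Phi$ is a polynomial $f:\mathbf A^n\to\mathbf A^1$. If $f$ has polynomial degree $a$, then $\Phi$ has degree $d=1+na$. The bounds hold for every monomialization by monoidal transforms along the given valuation.

\begin{Example}
Let $f=(y-x^e)^2-y^{2e}$, with $e\ge2$. Its two branches at the origin are smooth and have intersection multiplicity $e^2$. Let $\nu$ be the rank two valuation which follows one branch. In dimension two every nontrivial monoidal transform blows up the closed point, and lowers this multiplicity by one. So at least $e^2-1$ transforms are needed, while $d=4e+1$.
\end{Example}

\begin{Example}
Let $a_1,\dots,a_n$ be distinct primes in $[a,2a]$, where $a>n\ge2$. Put $f=\sum z_i^{a_i}$, $e=\prod a_i$ and $\lambda=\sum1/a_i<1$. Let $\nu$ be the monomial valuation with $\nu(z_i)=e/a_i$. Write $\ell$ for log discrepancy over $\mathbf A^n$. On the weighted blow up defined by $\nu$, the divisor of $f$ has normal crossings in the orbifold sense. Hence every divisorial valuation $\mu$ satisfies $\ell(\mu)\ge\lambda\mu(f)$, with equality only for $\nu$.

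Suppose that $f=\delta\prod y_j^{c_j}$ in $S'$, and let $\mu_j$ be the order along $y_j$. The Jacobian of $S'$ over $S$ is divisible by $\prod y_j^{\ell(\mu_j)-1}$, so
$$\lambda e=\ell(\nu)\ge\sum\nu(y_j)\ell(\mu_j)\ge\lambda\sum\nu(y_j)c_j=\lambda e.$$
Thus $\mu_j=\nu$, and $c_j=e\ge((d-1)/2n)^n$. So statement (2) of Theorem \ref{Main} fails with any exponent smaller than $n$.
\end{Example}

\begin{Example}
Let $f$ be the equation of the plane curve
$$x=t^{2^g},\qquad y=\sum_{i=1}^gt^{2^{g+1}-2^{g-i}}.$$
Its polynomial degree is less than $2^{g+1}$, and the branch at $t=0$ has $g$ characteristic exponents. Let $\nu$ follow this branch. The points blown up in an embedded resolution of the branch include $g$ maximal runs of satellite points \cite{Ca}.

Consider the points blown up in one stage. Those lying on an exceptional curve older than the stage form an initial segment, and all of them except possibly the first are satellite. Those lying on two exceptional curves of the stage form a final segment. All the others are free. So a stage meets at most two runs, and at least $g/2$ stages are needed. The order $\log d$ in Theorem \ref{Main} is therefore optimal.
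\end{Example}

\end{document}
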